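\documentclass[10pt,a4paper,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Main Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}

\begin{document}

\title{On the Generic Singularities of Embedded Lagrangian Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for generic initial data, in every dimension, a simple (in particular, multiplicity one) singularity of an embedded graded rational Lagrangian mean curvature flow is modelled either on two planes or on one irreducible special Lagrangian cone of small index. The index of a cone bounds from below the number of parameters needed to produce it.
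\end{abstract}

\tableofcontents

\section{Introduction}
Let $(X,J,\omega,\Omega)$ be a compact Calabi--Yau $m$-fold, $m\geq2$. Thomas--Yau \cite{TY} and Joyce \cite{Joyce} proposed to decompose a graded Lagrangian into special Lagrangians by running the {\it Lagrangian mean curvature flow (LMCF)}
\[
\frac{d}{dt}F_t=H_{F_t}
\]
and performing surgeries at its singularities. Such a programme needs a short list of singularities. By Neves \cite{Neves}, every tangent flow is a finite union of special Lagrangian cones, and finer blow-ups may be special Lagrangians or translating solitons. None of these classes is small. Besides the translators of Joyce--Lee--Tsui \cite{JLT}, there are those of Su \cite{Su}, who joined Grim Reaper cylinders by Lawlor necks to obtain any number of ends. The hope, expressed in \cite{Joyce} and for surfaces in \cite{Sz}, is that nearly all models disappear when the initial Lagrangian is generic.

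For surfaces, Sz\'ekelyhidi \cite{Sz} showed that a neck pinch can be made stable by a perturbation near the singular time. In higher dimensions, Li--Sz\'ekelyhidi \cite{LS} analysed singularities whose cone is integrable and has a smooth link, and Stolarski--Su \cite{SS} constructed singularities modelled on pairs of cohomogeneity one cones. We know of no result for $m\geq3$ that rules out a cone by perturbing the initial data. In this paper we prove such a result in all dimensions, allowing cones with singular links.

We first describe the singularities that we treat. Let $L_t$ be a closed graded rational LMCF with first singular time $T$. We call a singular point $(x,T)$ {\it simple} if the following conditions hold.
\begin{itemize}
\item[(S1)] $L_t$ is embedded for $t$ close to $T$.
\item[(S2)] There is no neighbourhood of $(x,T)$ in which the spacetime track splits into two disjoint relatively open sets, both accumulating at $(x,T)$.
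\item[(S3)] The rescalings $(T-t)^{-1/2}(L_t-x)$ converge as $t\to T$ to a multiplicity one cone $\cC$ whose singular set has zero capacity.
\end{itemize}
Condition (S2) excludes an accidental contact of two separate pieces at time $T$. The capacity condition is automatic if the link is smooth, or if $\cC$ has a single phase. In (S3) we say that the point is {\it modelled on} $\cC$. The {\it index} $\ind\cC$ is the number of eigenvalues in $[0,1)$ of $-\Delta+\frac12y\cdot\nabla$ on the regular part $\reg\cC$. For a smooth link, it counts the homogeneous harmonic functions of degree in $[0,2)$.

\begin{theorem*}
Let $L$ be a closed, connected, graded, rational Lagrangian in $X$, and let $\mathcal U\subset C^\infty(L)$ parametrize its small exact deformations. For initial data in a residual subset of $\mathcal U$, every simple singular point is modelled on a cone with $\ind\cC\leq2m+2$. In particular, either
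\begin{itemize}
\item[(i)] $\cC$ is the union of two Lagrangian planes, or
\item[(ii)] $\cC$ is an irreducible special Lagrangian cone, that is, $\reg\cC$ is connected.
\end{itemize}
More generally, a residual set of smooth $k$-parameter families in $\mathcal U$ only produces simple singular points with $\ind\cC\leq2m+2+k$.
\end{theorem*}

Two planes have index exactly $2m+2$, and for $m=2$ they occur for an open set of initial data \cite{Sz}. A union of $n$ planes needs at least $(n-2)(m+1)$ parameters. A union of two Harvey--Lawson $T^2$-cones in $\C^3$, a possibility raised in \cite{LS}, has index $14$ and needs at least six.

\begin{corollary}\label{corlink}
For generic initial data, a simple singular point with smooth link is modelled either on two transverse planes, or on a cone over a connected link whose Laplacian has at most $2m+1$ eigenvalues in $(0,2m)$.
\end{corollary}

In the second case the coordinate functions already supply $2m$ of these eigenvalues. For translators we obtain the following.

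\begin{corollary}\label{cortrans}
For generic initial data, every smooth blow-up limit at a simple singular point is special Lagrangian or has entropy at most two. In particular, none of the translators constructed in \cite{Su} occurs.
\end{corollary}

This is not the whole of Joyce's expectation. We say nothing about higher multiplicity, non-unique tangent flows, or flows that are immersed near time $T$. The capacity condition excludes two phases crossing along a hypersurface, as in the teardrops of \cite{Sz}. We also do not decide whether (ii) occurs, or whether Joyce--Lee--Tsui translators occur in (i).

The number $2m+2$ counts the position of the singularity, its time, and the value of the Liouville potential there. We show that two nearby flows sharing these data cannot differ by a growing mode of $\cC$, and the theorem follows by counting dimensions.

The difficulty is to compare two flows near $\sing\cC$. There neither flow is a graph over the other, and a family of flows joining them may become singular too early. For hypersurfaces one uses the avoidance principle, as in the genericity theory of Chodosh--Choi--Mantoulidis--Schulze \cite{CCMS}, which followed that of Colding--Minicozzi \cite{CM}. We replace it by a maximum principle for a Floer-theoretic spectral number $\ell(A,B)$, which equals $\max w$ when $B$ is the graph of $dw$ over $A$. This number is always attained at an intersection point of top degree, where the Lagrangian angles are ordered. The resulting principle needs no bound on curvature.

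The ordering of the angles is the mechanism behind Thomas--Yau uniqueness \cite{TY}. It was combined with Hamiltonian perturbations to give estimates near a special Lagrangian by Li \cite{Li} and in \cite{LS}. Spectral numbers go back to Viterbo \cite{Viterbo}, and we use Chekanov's small-energy Floer theory \cite{Chek}. Our blow-up argument with a spectral gap is in the style of Simon \cite{Simon}. Perturbations of initial data were earlier produced from the linearized flow by Sun--Xue \cite{SX}.

In section 2 we review rational Lagrangians and their singular points. Section 3 provides the building blocks: the spectrum of a cone, a barrier, and the spectral number. Section 4 contains the maximum principle. In section 5 we compare two flows with a common singular point, and in section 6 we perturb the initial data. The letters $c$ and $C$ denote positive constants which may change from line to line.

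\section{Rational Lagrangian Geometry}
\subsection{Preliminaries}
Fix $\hbar>0$ and a principal $\R/\hbar\Z$-bundle $\pi:P\to X$ with a connection form $\alpha$ satisfying $d\alpha=\pi^*\omega$. A {\it lift} of a Lagrangian immersion $F:L\to X$ is a map $\hat F:L\to P$ over $F$ with $\hat F^*\alpha=0$. We call $L$ {\it rational} if it has a lift for some such $P$. From now on, Lagrangians in $X$ are closed and connected, and they come with a lift and a grading $\theta:L\to\R$, so that $F^*\Omega=e^{i\theta}dV$.

The {\it speed} of a family $\hat F_s$ is $v_s=\alpha(\partial_s\hat F_s)$. The normal velocity is then $J\nabla v_s$, and the {\it length} of the family is $\int\sup|v_s|\,ds$. Over a Weinstein neighbourhood we write $\alpha=dz-p\cdot dq$. A lifted graph is then $\{p=du,\ z=u\}$ for an $\R/\hbar\Z$-valued {\it potential} $u$, and its speed is $\partial_su$.

We lift LMCF with speed $\theta$. For $h\in C^\infty(X)$, we lift the flow $\varphi_h^s$ of $J\nabla h$ with speed $h$, and we put $\varphi_h=\varphi_h^1$.

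The {\it action} of a point of $A\cap B$ is the difference $z_B-z_A\in\R/\hbar\Z$ of the lifts. By Sard's theorem, the set of actions has measure zero. Along a family of transverse intersection points,
\begin{equation}\label{action}
\frac{d}{ds}(z_B-z_A)=v_B-v_A.
\end{equation}
Let $A_t$ and $h_t$ be families. For $p_0\in A_t$, put $p_s=\varphi_{h_t}^s(p_0)$ and $\Pi_s=d\varphi^s_{h_t}(T_{p_0}A_t)$. Since $\Omega$ is parallel, the angle and the speed of $\widetilde A_t=\varphi_{h_t}(A_t)$ are
\begin{equation}\label{push}
\begin{split}
\theta_{\widetilde A}(p_1)&=\theta_A(p_0)+\int_0^1\tr_{\Pi_s}\nabla^2h_t\,ds,\\
v_{\widetilde A}(p_1)&=v_A(p_0)+\int_0^1\partial_th_t(p_s)\,ds.
\end{split}
\end{equation}
If $L^s_t$ is a family of solutions to LMCF, its speed in $s$ satisfies the heat equation $(\partial_t-\Delta)v=0$. So does $\theta$.

Cover $X$ by finitely many small coordinate balls $U$. For $x\in\overline U$, choose Darboux charts $\psi_x$ depending smoothly on $x$, with $\psi_x(0)=x$ and $d\psi_x(0)$ unitary. A point $\hat x\in\pi^{-1}(x)$ determines a trivialization over this chart with $\hat x=(0,0)$ and $\alpha=dz-\frac12(p\cdot dq-q\cdot dp)$.

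Moving $\hat x'$ to a nearby $\hat x$ moves the charts by a local Hamiltonian isotopy. Cutting off its Hamiltonian gives a lifted isotopy $\tau_s$ of $X$, which we call the {\it translation} from $\hat x'$ to $\hat x$. Its Hamiltonian is $O(\dist(\hat x,\hat x'))$ in every $C^j$, and $\tau_1$ identifies the two charts on a ball of fixed radius.

\subsection{Simple singular points}
Let $\cC\subset\C^m$ be a finite union of special Lagrangian cones, possibly of different phases. We write $\reg\cC$ for the set of nonzero points where its support is a smooth submanifold, and $\sing\cC$ for the rest of its support.

\begin{definition}
The cone $\cC$ is simple if it has multiplicity one and $\sing\cC$ has zero capacity. The latter means that for each $R$ there are Lipschitz functions $\chi_j:\cC\to[0,1]$ vanishing near $\sing\cC\cap\overline B_R$, such that $\chi_j\to1$ almost everywhere and $\int_{\cC\cap B_R}|\nabla\chi_j|^2\to0$.
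\end{definition}

\begin{remark}
The usual cut-off argument gives zero capacity when $\sing\cC$ has $\sigma$-finite $\mathcal H^{m-2}$-measure. This holds if the link is smooth. It also holds if $\cC$ has a single phase, for then $\cC$ is area-minimizing and its singular set is countably $(m-2)$-rectifiable \cite{DMS}.
\end{remark}

The convergence in (S3) is that of Radon measures in the chart $\psi_x$. Let $\Phi$ be the backward heat kernel at $(x,T)$, for an isometric embedding of $X$ in Euclidean space. Suppose that $\chi\geq0$ is a bounded function on the flow near $(x,T)$, with $\nabla\chi$ bounded away from $x$ or $\chi$ globally defined, and that $(\partial_t-\Delta)\chi\leq C$. Huisken's formula \cite{Huisken}, centred at points of the flow that tend to $(x,T)$, gives
\begin{equation}\label{mean}
\limsup_{(p,t)\to(x,T)}\chi(p,t)\leq\liminf_{t\to T}\int_{L_t}\chi\,\Phi.
\end{equation}

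\begin{lemma}\label{onepoint}
Under {\rm(S2)}, there is a point $\hat x\in\pi^{-1}(x)$ to which the lift of $L_t$ converges as $(p,t)\to(x,T)$.
\end{lemma}
\begin{proof}
Write $\alpha=dz-\lambda$ over the chart. On $L_t$ we have $dz=\lambda$ and $(\partial_t-\Delta)z=\theta-\tr_{TL_t}\nabla\lambda$, and both are bounded. Thus (\ref{mean}) applies to any smooth nonnegative function of $z$. Using bump functions with disjoint supports, we see that the number of limit values of $z$ at $(x,T)$ is at most the Gaussian density. If there were more than one, then near $(x,T)$ the values of $z$ would lie in disjoint arcs around them. This contradicts (S2).
\end{proof}

We also call $\hat x$ the singular point. Fix a metric $\mathbf d$ for the weak convergence of Radon measures on $\C^m$.

\begin{definition}
Let $0<\rho\leq\epsilon$. A flow is $(\epsilon,\rho)$-pinched to $\cC$ at $(x,T)$ if
\[
\mathbf d\big(|t|^{-1/2}\psi_x^{-1}(L_{T+t}),\,\cC\big)<\epsilon\quad\mbox{for }-\rho^2/\epsilon\leq t<0.
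\]
\end{definition}

\begin{lemma}\label{regularity}
Let $L^i_t$ be $(\epsilon_i,\rho_i)$-pinched to a simple cone $\cC$ at $(x_i,0)$, with $\epsilon_i\to0$, and let $\sigma_i\leq\rho_i$. Then the flows $s\mapsto\sigma_i^{-1}\psi_{x_i}^{-1}(L^i_{\sigma_i^2s})$ converge smoothly to $\cC$, as single graphs, on compact subsets of $\C^m\setminus\sing\cC$. The convergence is uniform for $s\in[-S,0)$, for every $S$.
\end{lemma}
\begin{proof}
Each slice with $s<0$ converges weakly to $\cC$. By the localized monotonicity formula, the small-scale Gaussian ratios near a point of $\reg\cC$ are at most slightly above one, for all $s<0$. White's regularity theorem \cite{White} then bounds the curvature and gives graphical convergence. Near a point outside $\cC$ the ratios are less than one, so the flows avoid that point.
\end{proof}

Fix a Weinstein neighbourhood of $\reg\cC$ that is equivariant under dilations; it comes from a standard neighbourhood of the Legendrian link. Where Lemma \ref{regularity} applies, the flows have potentials in this neighbourhood. Its coordinate $z$ differs from that of the Darboux chart by $O(|q|^2)$.

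\section{Building Blocks}
Throughout this section $\cC$ is a simple cone.

\subsection{The spectrum of a simple cone}
Let $d\nu=e^{-|y|^2/4}d\mathcal H^m$, and let $\mathcal H$ be the completion of $C_c^\infty(\reg\cC)$ under $\int(u^2+|\nabla u|^2)\,d\nu$. The form $\int|\nabla u|^2d\nu$ on $\mathcal H$ defines the self-adjoint operator $-\mathcal L=-\Delta+\frac12y\cdot\nabla$.

Its spectrum is discrete. Indeed, integrating $\operatorname{div}(u^2e^{-|y|^2/4}y)$ gives $\int|y|^2u^2d\nu\leq C\|u\|_{\mathcal H}^2$, so $L^2$-mass cannot escape to infinity. The Michael--Simon inequality \cite{MS} gives local $L^p$ bounds for some $p>2$, so it cannot concentrate on the null set $\sing\cC$. Rellich's theorem on compact subsets of $\reg\cC$ then shows that $\mathcal H\subset L^2(\nu)$ is compact.

Let $E$ be the sum of the eigenspaces with eigenvalue less than $1$, so that $\ind\cC=\dim E$. {\it Fix $\gamma\in(1,2)$ such that no eigenvalue lies in $[\gamma/2,1)$.} By zero capacity, there are cut-off functions $\zeta_j$ with compact support in $\reg\cC$ such that
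\begin{equation}\label{cutoff}
0\leq\zeta_j\leq1,\qquad\zeta_j\to1\ \mbox{a.e.},\qquad\int|\nabla\zeta_j|^2(1+|y|)^{4}\,d\nu\to0.
\end{equation}

\begin{lemma}\label{count}
If $\ind\cC\leq2m+2$, then $\reg\cC$ is connected or $\cC$ is a union of two planes.
\end{lemma}
\begin{proof}
Restrict a constant or a linear function to one component $\Sigma$ of $\reg\cC$, and extend it by zero. By (\ref{cutoff}) the result lies in $\mathcal H$, and it is an eigenfunction with eigenvalue $0$ or $\frac12$. Thus $\Sigma$ contributes at least $1+\dim\operatorname{span}\Sigma\geq m+1$ to the index.

If there is more than one component, there are therefore exactly two, and each is an open subset of an $m$-plane. By (\ref{cutoff}) again, the indicator function of each component has zero weak gradient on its plane. So each has full measure in that plane.
\end{proof}

\begin{lemma}\label{liouville}
Let $I=(-\infty,0)$ or $I=[s_0,0)$. Let $W$ be continuous on $\reg\cC\times I$ and solve $\partial_sW=\Delta W$ in the interior, with
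\[
|W(y,s)|\leq C(|y|+\sqrt{|s|})^\gamma.
\]
In the first case, $W=0$. In the second case, $W(\sqrt{|s_0|}\,\cdot\,,s_0)$ is orthogonal to $E$, and $W=0$ if $W(\cdot,s_0)=0$.
\end{lemma}
\begin{proof}
The function $\widetilde W(y,\tau)=W(e^{-\tau/2}y,-e^{-\tau})$ solves $\partial_\tau\widetilde W=\mathcal L\widetilde W$, and $\|\widetilde W\|_{L^2(\nu)}\leq Ce^{-\gamma\tau/2}$. Test the equation with $\zeta_j^2\widetilde W$ and use (\ref{cutoff}). This shows that $\nabla\widetilde W\in L^2_{loc}(L^2(\nu))$, and then that $\zeta_j\widetilde W\to\widetilde W$ in $L^2_{loc}(\mathcal H)$. Hence $\widetilde W$ is a weak solution with values in $\mathcal H$.

Its coefficient along an eigenfunction with eigenvalue $\lambda$ is therefore $ae^{-\lambda\tau}$, with $|a|\leq Ce^{(\lambda-\gamma/2)\tau}$. Letting $\tau\to\infty$ gives $a=0$ for $\lambda<\gamma/2$. In the first case, letting $\tau\to-\infty$ gives $a=0$ for $\lambda>\gamma/2$.
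\end{proof}

\subsection{The barrier}
Our barrier has to be a supersolution for every possible tangent plane, in all regions where the flow is not under control. For $x\in\C^m$ and $t<0$, put $d=|x|+\sqrt{|t|}$.

\begin{lemma}\label{barrier}
There are a smooth function $F$ on $\C^m$ and a compact set $Z\subset\C^m\setminus\sing\cC$ such that $f_0(x,t)=|t|^{\gamma/2}F(x/\sqrt{|t|})$ satisfies $f_0\geq cd^\gamma$ and $|D^jf_0|\leq C_jd^{\gamma-j}$, and
\[
\partial_tf_0-\tr_\Pi D^2f_0\geq c\,d^{\gamma-2}
\]
for every $m$-plane $\Pi$ and every $x\notin\sqrt{|t|}\,Z$.
\end{lemma}
\begin{proof}
At $t=-1$ the left side is
\[
\mathcal D_\Pi F:=\tfrac12(y\cdot DF-\gamma F)-\tr_\Pi D^2F.
\]
Let $R^2=2m+6$. Choose a smooth $F_0\geq2$ that equals $(|y|^2-2m-2)^{\gamma/2}$ for $|y|\geq R$. There it corresponds to a concave power of $|x|^2+(2m+2)t$, so
\[
\mathcal D_\Pi F_0\geq\gamma(|y|^2-2m-2)^{\gamma/2-1}\qquad\mbox{for }|y|\geq R.
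\]

We now correct $F_0$ near $S=\sing\cC\cap\overline B_R$. For $\sigma>0$, let $g_\sigma(y)=g(|y|^2)$, where $g'(a)=-(a+\sigma^2)^{-m/2}$ and $g(1)=0$. Then
\[
\tr_\Pi D^2g_\sigma\leq-2m\sigma^2(|y|^2+\sigma^2)^{-m/2-1},
\]
and $|g_\sigma|+|Dg_\sigma|\leq C|y|^{1-m}$ on bounded sets. Let $O\subset\cC\cap B_{R+1}$ be a neighbourhood of $S$ in $\cC$. Take $\sigma$ so small that $\cC\cap B_\sigma(y)\subset O$ for all $y\in S$, and set
\[
G(y)=\int_Og_\sigma(y-y')\,d\mathcal H^m(y').
\]

The monotonicity formula gives $ca^m\leq\mathcal H^m(\cC\cap B_a(y))\leq Ca^m$ for $y\in\cC$. It follows that $\tr_\Pi D^2G\leq0$ everywhere, and $\tr_\Pi D^2G\leq-c_1$ near $S$, with $c_1>0$ depending only on $m$. It also follows that $G$ is $O(\mathcal H^m(O)^{1/m})$ in $C^1(B_{R+3})$ and in $C^2(B_{R+3}\setminus B_{R+2})$.

Let $\chi$ be a cut-off function equal to $1$ on $B_{R+2}$ and supported in $B_{R+3}$. Put $F=F_0+M\chi G$, where $c_1M>2+\sup_{B_{R+1},\Pi}|\mathcal D_\Pi F_0|$. Since $\mathcal H^m(S)=0$, we may take $\mathcal H^m(O)$ as small as we like. Then $F\geq1$, and the required inequality holds for $|y|\geq R$ and on an open neighbourhood of $S$. Let $Z$ be the complement of that neighbourhood in $\overline B_R$.
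\end{proof}

We transplant $f_0$ to $X$ in a chart $\psi_x$, at a small scale $\rho$. Choose $b$ such that $f_0\leq b\rho^\gamma$ whenever $|x|,\sqrt{|t|}\leq2\rho$. Let $\Psi$ be smooth, concave and nondecreasing, equal to the identity on $[0,b\rho^\gamma]$ and constant on $[2b\rho^\gamma,\infty)$. For $-\rho^2\leq t<0$, define
\[
f=\Psi(f_0)+t.
\]
Outside a ball of radius $C\rho$ this is constant in space, so it extends to $X$. We have $c|t|^{\gamma/2}\leq f\leq C\rho^\gamma$ and $|\nabla f|\leq Cd^{\gamma-1}$. For $|x|\leq2\rho$, we have $f=f_0+t\geq cd^\gamma$.

Replacing the flat metric by that of $X$ changes $\tr_\Pi D^2f_0$ by $O(d^{\gamma-1})$, which is absorbed when $\rho$ is small. Since $\Psi$ is concave, we obtain
\begin{equation}\label{super}
\partial_tf-\tr_\Pi\nabla^2f\geq1\qquad\mbox{on }X\setminus\sqrt{|t|}\,Z,\mbox{ for every $m$-plane }\Pi.
\end{equation}

\subsection{The spectral number}
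A pair $(A,B)$ is {\it close} if $A$ and $B$ are joined by an isotopy of embedded Lagrangians of length less than $\hbar/100$. Spheres, and discs with boundary on $A$ or $B$, have area in $\hbar\Z$. So nothing bubbles below energy $\hbar$, however large the curvature of $A$ and $B$ is.

We recall the resulting Floer theory \cite{Chek, Oh}; see also \cite{KS}. For a transverse pair and $b-a<\hbar$, there are $\Z_2$-vector spaces $HF_*^{(a,b)}(A,B)$. The generators are the intersection points together with a representative of their action in $(a,b)$. The differential counts rigid holomorphic strips whose area is the drop in action. A point at which $TB$ is obtained from $TA$ by rotating through angles $\phi_j\in(0,\pi)$ has degree
\begin{equation}\label{degree}
\mu=\frac1\pi\Big(\sum_{j=1}^m\phi_j+\theta_A-\theta_B\Big).
\end{equation}
The theory has the following properties.
\begin{itemize}
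\item Raising $a$ or $b$ gives natural maps, which fit into the usual long exact sequences.
\item An isotopy of $A$ or $B$ of length less than $\delta$ gives continuation maps $HF^{(a,b)}\to HF^{(a+\delta,b+\delta)}$ in both directions, provided $b-a+2\delta<\hbar$. They commute with the natural maps, and their composites are the natural maps.
\item If $B$ is the graph of $dw$ over $A$ for a $C^2$-small Morse function $w$, and $(a,b)\subset(-\hbar/2,\hbar/2)$, one obtains the filtered Morse homology of $w$.
\end{itemize}

\begin{proposition}\label{floer}
There is a real number $\ell(A,B)$ for each close pair, with the following properties.
\begin{itemize}
\item[(a)] Along a family of close pairs, $\ell$ changes by at most the sum of the lengths of the two isotopies. Adding a constant to the lift of $B$ adds that constant to $\ell$.
\item[(b)] $\ell(A,B)$ is congruent to the action of a point of $A\cap B$. For a transverse pair, this point can be chosen so that $\theta_B<\theta_A$ there.
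\item[(c)] If $B$ is the graph of a $C^2$-small potential $w$ over $A$, then $\ell(A,B)=\max w$.
\end{itemize}
\end{proposition}
\begin{proof}
For a transverse pair, let $\ell$ be the infimum of those $c\in(-\hbar/8,\hbar/8)$ for which the natural map
\[
HF_m^{(-\hbar/4,\,\hbar/8)}(A,B)\longrightarrow HF_m^{(c,\,\hbar/4)}(A,B)
\]
vanishes. Use continuation to compare with a small graph over $A$, whose homology in degree $m$ is spanned by $[A]$. This shows that the image of the map is spanned by the class coming from $[A]$, and that $|\ell|<\hbar/100$.

It also shows that the natural map $HF^{(a,b)}\to HF^{(a+\hbar/50,\,b+\hbar/50)}$ vanishes when $\hbar/10<a<b<\hbar/3$. By the exact sequences, small changes of the three fixed endpoints therefore do not affect the definition. Continuation now gives the estimate in (a), and $\ell$ extends continuously to all close pairs. The last assertion of (a) holds because the complex is merely shifted.

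Suppose that no generator of degree $m$ has action in $[c-\delta,c+\delta]$. Then $HF_m^{(c-\delta,\hbar/4)}\to HF_m^{(c+\delta,\hbar/4)}$ is injective, so $\ell\neq c$. At a generator of degree $m$, (\ref{degree}) gives $\theta_B-\theta_A=\sum\phi_j-m\pi<0$. This proves (b) for transverse pairs, and the general case follows by approximation. Finally, (c) is Morse theory.
\end{proof}

\section{A Floer-Theoretic Maximum Principle}
\subsection{The comparison principle}
One should read $\ell(A,B)\leq0$ as saying that $B$ lies below $A$.

\begin{lemma}\label{comparison}
Let $(A_s,B_s)$, $s\in[0,1]$, be a smooth family of close pairs with $\ell(A_0,B_0)\leq0$. Suppose that $v_B<v_A$ at every intersection point with action $0$ and $\theta_B\leq\theta_A$. Then $\ell(A_s,B_s)\leq0$ for all $s$.
\end{lemma}
\begin{proof}
By compactness, there is $\kappa>0$ such that $v_B<v_A$ at all intersection points with action in $[-\kappa,\kappa]$ and $\theta_B\leq\theta_A$. The same $\kappa$ works after a sufficiently small perturbation of the family. By Sard's theorem, we may apply to all $B_s$ one arbitrarily small Hamiltonian diffeomorphism so that the pair is transverse for $s$ in an open set of full measure.

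The function $\ell(s)$ is Lipschitz. On this open set, by Proposition \ref{floer}(b), it is locally a selection from finitely many smooth functions, namely the actions of the points with $\theta_B<\theta_A$. By (\ref{action}), $\ell'(s)<0$ for almost every $s$ with $|\ell(s)|<\kappa$. Hence $\ell(s)\leq\max\{\ell(0),0\}$. Now let the perturbation tend to zero.
\end{proof}

\subsection{Recovering the potential}
We also need to pass from $\ell\leq0$ back to a pointwise inequality on the regular part, at scales much smaller than the length of an isotopy from $A$ to $B$.

Let $O$ be a small ball in the link of $\reg\cC$, and let $O'$ be the concentric ball of half the radius. For $0<\sigma\leq\rho/100$, consider the conical tubes
\[
\Gamma=\{ay:y\in O,\ \sigma<a<\rho\},\qquad\Gamma'=\{ay:y\in O',\ 2\sigma<a<\rho/2\}.
\]
Let $\mathcal N=\{(q,p):q\in\Gamma,\ |p|<c_0|q|\}$. Here $c_0=c_0(O)$ is so small that $\overline{\mathcal N}$ lies in the Weinstein neighbourhood and meets $\cC$ only in the zero section. We regard $\mathcal N$ as a subset of $X$ by a chart $\psi_x$.

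\begin{lemma}\label{visible}
There is $\kappa=\kappa(O)>0$ such that the following holds for all small $\rho$. Let $A$ and $B$ be joined by an embedded isotopy of length at most $\kappa\rho^2$. Suppose that $A\cap\mathcal N$ and $B\cap\mathcal N$ are graphs over $\Gamma$ contained in $\{|p|\leq\kappa|q|\}$. Suppose also that the difference $u=u_B-u_A$ of their potentials is represented by a real function with $|u|\leq\kappa|q|^2$. If $\ell(A,B)\leq0$, then $u\leq0$ on $\Gamma'$.
\end{lemma}
\begin{proof}
Suppose that $u(q_0)>0$ for some $q_0\in\Gamma'$. Subtract a tiny constant from the lift of $B$. We may then assume that $\ell(A,B)<0$, that $u(q_0)>0$, that $|u|\leq2\kappa|q|^2$, and that no intersection point has action $0$. In particular, $0$ is a regular value of $u$.

We shall deform $B$ inside $\mathcal N$ by changing $u$ on a compact subset of $\Gamma$, always keeping $0$ a regular value. Then no intersection point ever has action $0$, so $\ell$ stays negative by Proposition \ref{floer}.

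Choose a ball $D\Subset\Gamma'$ of radius comparable to $\rho$, at distance $\rho/4$ from the origin. Choose a bump function $k\geq0$ supported in $D$, with $|dk|\leq c_0|q|/4$ and $\max k=c_1\rho^2$, whose only critical values are $0$ and $\max k$. Here $c_1>0$ depends only on $O$. Since $\Gamma'$ is connected, there is a compactly supported isotopy $\Xi_s$ of $\Gamma'$ such that $\Xi_1(D)\subset\{u>0\}$. Let $\zeta$ be a cut-off function with compact support in $\Gamma$, equal to $1$ on $\Gamma'$, with $|\nabla\zeta|\leq C/|q|$. For a tiny $\delta>0$, perform the following deformations, each for $s\in[0,1]$.
\begin{enumerate}
\item Replace $u$ by $(1-s(1-\delta)\zeta)u$. This ends at $\delta u$ on $\Gamma'$.
\item On $\Gamma'$, replace $\delta u$ by $\delta u\circ\Xi_s$. Call the resulting Lagrangian $B'$.
\item Add $sk$. The function being modified is already positive on $D$.
\end{enumerate}
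Each step keeps $0$ a regular value. If $\delta$ is small enough in terms of $\Xi_s$, the first two steps stay in $\{|p|\leq C\kappa|q|\}$ and have length at most $C\kappa\rho^2$.

Extend $k$ to $X$ by a cut-off in $p$, so that the third step is its Hamiltonian flow. We conclude that $\ell(A,\varphi_kB')<0$.

On the other hand, the only actions of the pair $(A,\varphi_k^sA)$ are $0$ and $s\max k$. By Proposition \ref{floer}(c) for small $s$, and then by continuity, $\ell(A,\varphi_kA)=c_1\rho^2$. Since $B'$ is joined to $A$ by an isotopy of length $C\kappa\rho^2$, we get
\[
\ell(A,\varphi_kB')\geq(c_1-C\kappa)\rho^2.
\]
This is positive for small $\kappa$, a contradiction.
\end{proof}

\section{Flows with a Common Singular Point}
Fix a simple cone $\cC$ and one of the balls $U$. Since $C_c^\infty(\reg\cC)$ is dense in $L^2(\nu)$, there is a subspace $V\subset C_c^\infty(\C^m\setminus\sing\cC)$ on which restriction to $\cC$, followed by orthogonal projection to $E$, is an isomorphism. Thus $\dim V=\ind\cC$. For $\xi\in V$, put $\|\xi\|=\sup|\xi|$ and
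\[
\xi_{x,r}=\xi\big(r^{-1}\psi_x^{-1}(\cdot)\big)\in C^\infty(X).
\]

\begin{proposition}\label{key}
There is $\epsilon>0$, depending only on $\cC$, $V$ and the ambient data, for which the following situation is impossible.

The flows $A_t$ and $A_t'$ have simple singular points $\hat x$ and $\hat x'$ over $U$ at time $0$, at which they are $(\epsilon,\rho)$-pinched to $\cC$. They are embedded for $-r^2\leq t<0$, and $r^2(1+\sup|\theta|)\leq\epsilon\rho^2$ for both flows on this interval. Let $B_t=\tau_1(A'_t)$, where $\tau_s$ is the translation from $\hat x'$ to $\hat x$. There is $\xi\in V$ with $0<\|\xi\|\leq\epsilon r^2$ such that
\begin{itemize}
\item[(a)] $\dist(\hat x,\hat x')\leq\epsilon\|\xi\|$;
\item[(b)] $A_{-r^2}$ is joined to $B_{-r^2}$ by an embedded isotopy $B^s$, $s\in[0,1]$, whose speed satisfies $|v_s-\xi_{x,r}|\leq\epsilon\|\xi\|$, and whose members are $\epsilon$-close to $A_{-r^2}$ in $C^1$ after rescaling lengths by $r^{-1}$.
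\end{itemize}
\end{proposition}

The proof occupies the rest of this section. Suppose that there is a sequence of such configurations with $\epsilon\to0$. We omit its index, and $o(1)$ refers to this sequence.

We work in the chart at $\hat x$. In this chart both lifts converge to the origin at the singular point, and Lemma \ref{regularity} applies to both $A_t$ and $B_t$. The speed of $A_t$ is $\theta_A$. By (a),
\begin{equation}\label{eta}
\eta:=\sup|v_B-\theta_B|=o(\|\xi\|).
\end{equation}

\subsection{The difference of the potentials}
For a compact set $K\subset\reg\cC$, let
\[
\mathcal R_K=\{(ay,t):y\in K,\ -r^2\leq t<0,\ \sqrt{|t|}\leq a\leq\rho\}.
\]
Far enough along the sequence, both flows are graphs over $\mathcal R_K$. Let $w=u_B-u_A$. By Lemma \ref{regularity}, $|\nabla w|=o(a)$ on $\mathcal R_K$, and $\theta_B-\theta_A$ is within $o(1)$ of $\pi\Z$. By (b) and continuity, $\theta_B-\theta_A=o(1)$. Hence $\partial_tw=o(1)$.

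By Lemma \ref{onepoint}, $w(ay,-a^2)\to0$ in $\R/\hbar\Z$ as $a\to0$. Integrate first along this curve, and then radially at a fixed time. We find that $w$ is represented by a real function with
\begin{equation}\label{small}
|w|\leq o(1)\,a^2\qquad\mbox{on }\mathcal R_K.
\end{equation}
Integrating the speed in (b) gives, uniformly for $y\in K$,
\begin{equation}\label{initial}
w(ry,-r^2)=\xi(y)+o(\|\xi\|).
\end{equation}

Fix a compact set $K_0\subset\reg\cC$ that contains the intersections of $\cC$ with a neighbourhood of $Z$ and with the supports of all functions in $V$. Define
\[
N=\sup\Big\{\frac{|w(q,t)|}{f(q,t)}:\ -r^2\leq t<0,\ q\in\sqrt{|t|}\,K_0\Big\}.
\]
Since $\gamma<2$, (\ref{small}) shows that the supremum is attained, at some time $t=-\sigma^2$. By (\ref{initial}) and (\ref{small}),
\begin{equation}\label{N}
N\geq c\,\|\xi\|\,r^{-\gamma},\qquad N\sigma^{\gamma-2}=o(1).
\end{equation}

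\subsection{The uniform estimate}
The next lemma extends the bound on $w$ from $K_0$ to all of $\reg\cC$, with a constant that does not degenerate near $\sing\cC$ or at infinity.

\begin{lemma}\label{uniform}
There is a constant $\Lambda$ with the following property. For every compact $K\subset\reg\cC$ and every $\delta\in(0,1)$, far enough along the sequence,
\[
|w|\leq(\Lambda+1)Nf\qquad\mbox{for }q\in\sqrt{|t|}\,K,\quad-r^2\leq t\leq-\delta\sigma^2.
\]
\end{lemma}
\begin{proof}
Put $h_t=\Lambda Nf(\cdot,t)$. By (\ref{N}), we can fix $\Lambda\geq2$ so that $h_{-r^2}>2\|\xi\|$ on $X$. On the given time interval, $Nd^{\gamma-2}=o(1)$. Hence $\varphi^s_{h_t}$ moves points by $o(d)$, and $|D^2h_t|=o(1)$ for $|x|\leq2\rho$. It follows that $\widetilde A_t=\varphi_{h_t}(A_t)$ is again a graph over each $\mathcal R_K$, with potential
\begin{equation}\label{shift}
u_A+(1+o(1))\,h_t.
\end{equation}

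We have $\sup h_t\leq CN\rho^\gamma=o(\rho^2)$. The isotopy in (b) and the two flows on $[-r^2,0)$ also have length $o(\rho^2)$. Thus every pair used below is joined by an embedded isotopy of length $o(\rho^2)$, and is close. We claim that
\begin{equation}\label{ordered}
\ell(\widetilde A_t,B_t)\leq0\qquad\mbox{for }-r^2\leq t\leq-\delta\sigma^2.
\end{equation}

At $t=-r^2$, apply Lemma \ref{comparison} to the family $(\varphi^s_{h_t}A_t,B^s)$. It starts with $\ell=0$, and its speeds satisfy $v_s<2\|\xi\|<h_t$. So (\ref{ordered}) holds initially.

For later times, we check the hypothesis of Lemma \ref{comparison} for $(\widetilde A_t,B_t)$. Let $p_1=\varphi_{h_t}(p_0)$ be an intersection point with action $0$ and $\theta_B\leq\theta_{\widetilde A}$.

Suppose that the trajectory $p_s=\varphi_{h_t}^s(p_0)$ meets $\sqrt{|t|}\,Z$. Then by Lemma \ref{regularity}, $p_1$ lies on the two graphs over $\sqrt{|t|}\,K_0$. By (\ref{shift}) and the definition of $N$, its action is represented by the small number $w-(1+o(1))h_t<0$. This is impossible.

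So (\ref{super}) holds along the whole trajectory. By (\ref{push}), (\ref{eta}) and (\ref{N}),
\begin{align*}
v_B-v_{\widetilde A}&\leq\theta_{\widetilde A}(p_1)+\eta-\theta_A(p_0)-\int_0^1\partial_th_t(p_s)\,ds\\
&=\eta+\int_0^1\big(\tr_{\Pi_s}\nabla^2h_t-\partial_th_t\big)(p_s)\,ds\ \leq\ \eta-\Lambda N\ <\ 0.
\end{align*}
This proves (\ref{ordered}).

Now cover the directions of $K$ by finitely many balls $O'$. Apply Lemma \ref{visible} to $(\widetilde A_t,B_t)$, on tubes running from a small multiple of $\sqrt{|t|}$ out to $\rho$. Its hypotheses follow from Lemma \ref{regularity}, (\ref{small}) and (\ref{shift}), since $r=o(\rho)$. We obtain $w\leq(1+o(1))h_t$ on $\sqrt{|t|}\,K$. Exchanging $A$ and $B$ gives the same bound for $-w$.
\end{proof}

\subsection{Blow-up}
\begin{proof}[Proof of Proposition \ref{key}]
Define
\[
W_\epsilon(y,s)=\frac{w(\sigma y,\sigma^2s)}{N\sigma^\gamma},\qquad s_\epsilon:=-\frac{r^2}{\sigma^2}\leq s<0.
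\]
By Lemma \ref{uniform}, on each compact subset of $\reg\cC\times(-\infty,0)$ we eventually have $|W_\epsilon|\leq C(|y|+\sqrt{|s|})^\gamma$ for $s\geq s_\epsilon$. The constant $C$ does not depend on the subset. By the choice of $\sigma$, we have $|W_\epsilon(\cdot,-1)|\geq c$ somewhere in $K_0$.

The angle of a graph is a smooth function of the first and second derivatives of its potential. Since $\cC$ is minimal, the linearization of this function at $\cC$ is $\Delta$. Subtracting the equations $\partial_tu_A=\theta_A$ and $\partial_tu_B=\theta_B+O(\eta)$ gives
\[
\partial_sW_\epsilon=a_\epsilon^{jk}\nabla_j\nabla_kW_\epsilon+b_\epsilon\cdot\nabla W_\epsilon+O(\eta N^{-1}\sigma^{2-\gamma}).
\]
By Lemma \ref{regularity}, this equation converges locally to the heat equation on $\reg\cC$, with smoothly converging coefficients. Pass to a subsequence with $s_\epsilon\to s_0\in[-\infty,-1]$. By interior parabolic estimates, $W_\epsilon$ subconverges locally uniformly for $s>s_0$ to a solution $W$ of the heat equation, with the growth bound of Lemma \ref{liouville}.

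If $s_0=-\infty$, then $W\neq0$, which contradicts Lemma \ref{liouville}.

If $s_0$ is finite, then (\ref{initial}) and (\ref{N}) show that $W_\epsilon(\sqrt{|s_\epsilon|}\,\cdot\,,s_\epsilon)$ subconverges locally uniformly to the restriction of some $\xi_\infty\in V$. By local barriers, the convergence of $W_\epsilon$ is then uniform up to the initial time. So again $W\neq0$. Lemma \ref{liouville} shows that $\xi_\infty|_{\cC}$ is orthogonal to $E$. By the choice of $V$, this forces $\xi_\infty=0$. The same lemma then gives $W=0$, a contradiction.
\end{proof}

\section{Perturbation}
\subsection{Setting up the perturbation problem}
Fix a lifted, possibly immersed Lagrangian $L$, with a Weinstein neighbourhood. Let $\mathcal U$ be a small convex open neighbourhood of $0$ in $C^\infty(L)$. For $g\in\mathcal U$, let $L^g_t$ be the flow starting from the graph with potential $g$.

Fix $k\geq0$. Call $g$ {\it bad} if $L_t^g$ has a simple singular point modelled on a cone of index greater than $2m+2+k$. For each bad $g$, choose one such point $(\hat x(g),T(g))$. We divide the bad data into countably many classes.

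For each $U$ and each simple cone $\cC$ with $\ind\cC>2m+2+k$, choose $V$ and $\epsilon$ as in Proposition \ref{key}. The space of Radon measures is separable, so countably many of the balls $\{\mathbf d(\cdot,\cC)<\epsilon\}$ cover all such cones. Thus each bad flow is $(\epsilon,\rho)$-pinched to one of countably many cones $\cC$, for some rational $\rho$.

Next choose a rational $r_1>0$ such that the flow is embedded on $[T-4r_1^2,T)$ and $4r_1^2(1+\sup|\theta|)\leq\epsilon\rho^2$. Finally, choose a rational $t_1>0$ close to $T-r_1^2$, and a point $x_1$ close to $x$ from a countable dense subset of $U$. We take them so close that $r=\sqrt{T-t_1}$ satisfies $r_1/2\leq r\leq2r_1$ and
\begin{equation}\label{centre}
\sup_X|\xi_{x,r}-\xi_{x_1,r_1}|\leq\tfrac\epsilon4\|\xi\|\qquad\mbox{for all }\xi\in V.
\end{equation}
A {\it class} $\mathcal E$ is the set of bad $g$ with given $(U,\cC,\rho,r_1,t_1,x_1)$. On a class, $(\hat x,T)$ ranges over a bounded subset of the $(2m+2)$-dimensional manifold $P\times\R$.

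\subsection{Separation of singular points}
\begin{lemma}\label{separate}
For each $g_0\in\mathcal E$ there are an open neighbourhood $\mathcal O$ of $g_0$, a linear map $V\to C^\infty(L)$, $\xi\mapsto\tilde\xi$, and $\kappa>0$ with the following property. If $g,g'\in\mathcal E\cap\mathcal O$ and $0<\|\xi\|\leq\kappa$, then
\[
\|g'-g-\tilde\xi\|_{C^0}+\dist(\hat x(g),\hat x(g'))+|T(g)-T(g')|>\kappa\|\xi\|.
\]
\end{lemma}
\begin{proof}
Solving the heat equation along $L_t^{g_0}$ from time $0$ to time $t_1$ defines a map $C^\infty(L)\to C^0(L)$. This map has dense range. Indeed, a measure annihilating the range gives a solution of the adjoint equation that is smooth on $[0,t_1)$ and vanishes at $t=0$. It vanishes identically by backward uniqueness \cite{LM}.

We can therefore choose $\xi\mapsto\tilde\xi$ so that the solution with initial value $\tilde\xi$ differs at time $t_1$ from the restriction of $\xi_{x_1,r_1}$ by at most $\frac\epsilon4\|\xi\|$.

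Let $\mathcal O$ be a small convex neighbourhood of $g_0$, and let $\kappa$ be small. Suppose that the inequality fails for $g$, $g'$ and $\xi$. Write $T=T(g)$ and $T'=T(g')$. Put
\[
A_t=L^g_{T+t},\qquad A_t'=L^{g'}_{T'+t},\qquad r^2=T-t_1,
\]
and consider the isotopy
\[
B^s=\tau_s\Big(L^{g+s(g'-g)}_{t_1+s(T'-T)}\Big),\qquad s\in[0,1].
\]
It joins $A_{-r^2}$ to $\tau_1(A'_{-r^2})$. As $\mathcal O$ and $\kappa$ shrink, its members converge smoothly to the embedded Lagrangian $L^{g_0}_{t_1}$.

The speed of $B^s$ is the sum of three terms. The first is the solution of the heat equation with initial value $g'-g$. The second is $(T'-T)\theta$, and the third is the Hamiltonian of the translation. The last two terms are $O(\kappa\|\xi\|)$. By the maximum principle, replacing $g'-g$ by $\tilde\xi$ changes the first term by at most $\kappa\|\xi\|$.

Now use (\ref{centre}) and the smooth dependence of the heat equation on the flow. For small $\mathcal O$ and $\kappa$, the speed is within $\epsilon\|\xi\|$ of $\xi_{x,r}$. We may also assume that $\kappa\leq\epsilon r_1^2/4$. This is the situation excluded by Proposition \ref{key}.
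\end{proof}

\subsection{Generic families of initial data}
The following theorem, together with Lemma \ref{count}, is the Main Theorem.

\begin{theorem}\label{final}
For $k\geq0$, the families $G\in C^\infty([0,1]^k,\mathcal U)$ whose image contains a bad point form a meagre set.
\end{theorem}
\begin{proof}
There are countably many classes $\mathcal E$. Since $C^\infty(L)$ is second countable, each class is covered by countably many of the neighbourhoods $\mathcal O$ of Lemma \ref{separate}. So it suffices to show that the set $\mathcal B$ of families meeting one fixed $\mathcal E\cap\mathcal O$ is nowhere dense.

Suppose instead that $\mathcal B$ is dense in a neighbourhood of some family $G$. Put $I=\dim V>2m+2+k$. Fix a ball about $0$ in $V$, of diameter less than $\kappa$, so small that the family $G+\tilde\xi$ lies in this neighbourhood for each $\xi$ in the ball.

For large $n$, choose $n^I$ points $\xi_j$ in the ball, at mutual distances at least $c/n$. Choose $G_j\in\mathcal B$ within $n^{-2}$ of $G+\tilde\xi_j$ in $C^0$, and parameters $\beta_j\in[0,1]^k$ with $g_j=G_j(\beta_j)\in\mathcal E\cap\mathcal O$.

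The $n^I$ points $(\hat x(g_j),T(g_j),\beta_j)$ lie in a fixed compact subset of a manifold of dimension $2m+2+k$. So two of them, with indices $i\neq j$, are at distance
\[
O\big(n^{-I/(2m+2+k)}\big)=o(1/n).
\]
For this pair, in $C^0$,
\[
g_j-g_i-(\tilde\xi_j-\tilde\xi_i)=G(\beta_j)-G(\beta_i)+O(n^{-2})=o(1/n).
\]
Since $\|\xi_j-\xi_i\|\geq c/n$, this contradicts Lemma \ref{separate} for large $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corlink}]
By separation of variables, an eigenvalue $a(a+m-2)$ of the link, with $a\geq0$, gives the eigenvalues $\frac a2+j$ of $-\mathcal L$, for $j=0,1,\dots$. Thus $\ind\cC$ is the number of eigenvalues of the link in $[0,2m)$. A connected link has exactly one zero eigenvalue, and two planes have a smooth link only if they are transverse. The result now follows from the Main Theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cortrans}]
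In case (i) of the Main Theorem, the Gaussian density at $(x,T)$ is two. By Huisken's formula, every blow-up limit then has entropy at most two.

In case (ii), Lemma \ref{regularity} and continuity in time show that, after rescaling, $\theta$ converges to a single constant $\bar\theta$ on compact subsets of $\reg\cC$. Since $\theta$ is bounded, $\int(\theta-\bar\theta)^2\Phi\to0$. By (\ref{mean}), $\theta\to\bar\theta$ at $(x,T)$. So every smooth blow-up limit is special Lagrangian.

The translators of \cite{Su} are not minimal. They are asymptotic to at least two Grim Reaper cylinders, each with two flat ends, so their entropy is at least four.
\end{proof}

\end{document}
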